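\documentclass[prl,twocolumn]{revtex4}
\usepackage{amsmath,amsfonts,paralist}
\newcommand{\E}{\mathbb{E}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\atanh}{\operatorname{atanh}}

\begin{document}

\title{Replica symmetry breaking in diluted one-dimensional $\pm J$ spin glasses with power law decaying interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that replica symmetry is broken in a one-dimensional spin glass with
$\pm1$ couplings, present with a probability that decays as $r^{-\rho}$, at any
fixed mean coordination number $z>2$. At low temperature the link overlap and
the modulus of the site overlap jump when two replicas share an arbitrarily
small fraction of their spins. This excludes the droplet and the
trivial-non-trivial scenarios. The proof covers the pure power law for $\rho$
close to $1$, and every $1<\rho<7/5$ if the power law sets in at a large, fixed
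distance. It thus reaches beyond the mean-field range $\rho\le4/3$.
\end{abstract}

\maketitle

Whether the many states of the mean-field spin glass \cite{Parisi} survive when
interactions decay with distance is an old question. Replica symmetry breaking
(RSB) competes with the droplet theory \cite{FH} and with the
trivial-non-trivial (TNT) scenario \cite{TNT}. Chains with power law
interactions \cite{KAS} are a standard testing ground. Leuzzi, Parisi,
Ricci-Tersenghi and Ruiz-Lorenzo \cite{LPRR} introduced a diluted chain with
$\pm1$ couplings. Their simulations indicated that both the site and the link
overlap behave as RSB predicts.

Rigorous results have recently appeared for the fully connected Gaussian chain.
Franz \cite{Franz} and Okuyama and Ohzeki \cite{OO} proved spin-glass order.
Franz also proved that the site overlap fluctuates in part of the range
$1<\rho<2$, and Franz, Parisi and Ricci-Tersenghi \cite{FPR} proved it in the
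whole range, with or without a field. Refs.~\cite{Franz,FPR} use the
log-concavity of the law of all the couplings. This property fails both under
dilution and for $\pm1$ couplings. Ref.~\cite{FPR} leaves the diluted chain to a
paper in preparation, which we have not seen.

Here we treat the diluted $\pm1$ chain at fixed coordination number, and the
link overlap together with the site overlap. We use log-concavity only for some
very weak effective bonds that the random graph produces by itself. All the
other disorder is held fixed.

The model is a ring of $N$ Ising spins with
${\cal H}=-\sum_{i<j}J_{ij}\sigma_i\sigma_j$. The couplings are independent.
Each $J_{ij}$ equals $+1$ or $-1$ with probability $p_{ij}/2$ each, and is zero
otherwise, where
\begin{equation}
p_{ij}=p(r_{ij})\propto(r_{ij}+K)^{-\rho},\qquad \sum_{j\ne i}p_{ij}=z .
\end{equation}
Here $r_{ij}$ is the distance on the ring and $K\ge0$. Ref.~\cite{LPRR} has
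$K=0$ and $z=6$. We put $\theta=\tanh\beta$, $\mu_j=p_{0j}/z$, $D=K+1$ and
\begin{equation}
\delta=(\rho-1)/D .
\end{equation}
Comparing the normalization with an integral gives, for $\delta\le1$ and large
$N$,
\begin{equation}
\tfrac z4(\rho-1)D^{\rho-1}(r+D)^{-\rho}\le p(r)\le z\delta .
\label{p}
\end{equation}
We always assume (\ref{p}) and $z\delta\le1/2$. The overlaps are
\begin{equation}
q=\frac1N\sum_i\sigma^1_i\sigma^2_i,\quad
q_l=\frac1{zN}\sum_{i,j}J_{ij}^2\sigma^1_i\sigma^1_j\sigma^2_i\sigma^2_j .
\end{equation}

To select a state, draw an equilibrium configuration and pin each spin to its
value in that configuration, independently with probability $\epsilon$. Let
$\langle\cdot\rangle_\epsilon$ be the Gibbs average conditioned on the pins,
and let $\E$ average over all the remaining randomness. Each replica of
$\langle\cdot\rangle_\epsilon$, taken alone, is still an equilibrium
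configuration. Conditioning increases mean squares, so
$\E\langle q\rangle_\epsilon$ and $\E\langle q_l\rangle_\epsilon$ are
nondecreasing in $\epsilon$. The three theories differ when $\epsilon\to0$
after $N\to\infty$.
\begin{compactenum}
\item Droplet theory: the pins only choose the global sign, so neither $|q|$
nor $q_l$ changes.
\item TNT scenario: the pins choose among states that differ on a vanishing
fraction of the bonds, so $q_l$ does not change.
\item RSB theory: the pins choose among states that differ everywhere, so both
overlaps jump.
\end{compactenum}

\medskip\noindent{\bf Theorem.} {\it Let $z>2$ and $1<\rho_*<7/5$. There is
$\beta_0(z)$ such that, for each $\beta\ge\beta_0$, there are $\delta_0,c>0$
with the following property. If $1<\rho\le\rho_*$ and $\delta\le\delta_0$, then
for every $\epsilon>0$}
\begin{align}
\liminf_{N\to\infty}\big[\E\langle q_l\rangle_\epsilon-\E\langle q_l\rangle_0\big]&\ge c,
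\label{link}\\
\liminf_{N\to\infty}\big[\E\langle q\rangle_\epsilon-\E\langle|q|\rangle_0\big]&\ge c .
\label{site}
\end{align}

The parameters $z,\beta,\rho,K$ stay fixed as $N\to\infty$. The regimes covered
are listed in Tab.~\ref{tab}. By (\ref{site}), the Edwards--Anderson parameter
$\lim_{\epsilon\to0}\liminf_N\E\langle q\rangle_\epsilon$ is positive.

\begin{table}[b]
\begin{tabular}{|l|l|l|}
\hline
$K=0$ & $\rho$ close to $1$ & model of Ref.~\cite{LPRR}\\
$K$ large & $1<\rho\le4/3$ & mean-field range\\
$K$ large & $4/3<\rho<7/5$ & infrared divergent range\\
\hline
\end{tabular}
\caption{Regimes covered by the Theorem, for any $z>2$ and low temperature.}
\label{tab}
\end{table}

The jump also gives a singularity in the free energy of two coupled replicas,
which is a standard test of RSB \cite{CPPS}. Let
$\Phi_N(t)=N^{-1}\E\log\langle e^{tNq_l}\rangle_0$. For a given pinned set $S$,
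the law of two replicas that share their pins has relative entropy at most
$|S|\log2$ with respect to two independent replicas. Hence
$\Phi_N(t)\ge t\,\E\langle q_l\rangle_\epsilon-\epsilon\log2$ for all $t$ and
$\epsilon$. Use $\epsilon=0$ for $t<0$ and $\epsilon\downarrow0$ for $t>0$.
Every limit point $\Phi$ of $\Phi_N$ then satisfies
$\Phi'(0^+)-\Phi'(0^-)\ge c$.

The proof has two parts. The first shows that any positive density of pins
suppresses connected correlations at the typical bond length. The second shows
that this is impossible unless the pins change the local correlations. Write
$m_i=\langle\sigma_i\rangle_\epsilon$,
$C_{ij}=\langle\sigma_i\sigma_j\rangle_\epsilon-m_im_j$ and
\begin{gather}
\chi=\sum_j\E C_{0j}^2,\qquad\|\nu\|^2=\sum_{i,j}\nu_i\nu_j\,\E C_{ij}^2,\\
{\cal J}=\sum_j\mu_j\,\E\big(\langle\sigma_0\sigma_j\rangle_\epsilon-\langle\sigma_0\sigma_j\rangle_0\big)^2 .
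\end{gather}
The kernel $\E C_{ij}^2$ is positive semidefinite, translation invariant and
between $0$ and $1$. Thus $\|\cdot\|$ is a seminorm, bounded by the $\ell^1$
norm.

\medskip\noindent{\bf Proposition 1.} {\it Fix $z,\beta>0$, $1<\rho_*<7/5$ and
$\eta\in(0,1)$. If $\rho\le\rho_*$ and $\delta$ is small enough, then for every
$\epsilon\in(0,1/2]$ and all large $N$ there is a pin density in
$[\epsilon/2,\epsilon]$ at which $\chi\le2/\epsilon$ and
$\|\mu\|\le C\sqrt\eta$. Here $C$ is universal, and the threshold on $\delta$
does not depend on $\epsilon$.}

\medskip\noindent{\bf Proposition 2.} {\it For $z>2$ and $\beta\ge\beta_0(z)$
there is $c_0>0$ such that $\delta,\epsilon,\|\mu\|\le c_0$ implies
${\cal J}\ge c_0$.}
\medskip

We start with Proposition 1. Let $V(R)=\|\nu\|^2$, with $\nu$ uniform on an arc
of $R$ sites. For even $R$, let $V_e(R)$ be the same quantity for the even
sites of the arc. The triangle inequality and the positivity of the entries
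give $V\le V_e\le4V$. We shall bound $V(R)$ in terms of $V(R')$, with
$R'\gg R$.

Let $4\le\ell\le R\le R'\le N/2$ be powers of two, and let $k\ge2$. Split an
arc $I$ of $R'$ sites into arcs $a,b,\dots$ of $R$ sites, and split these into
cells of $\ell$ sites. Independently mark as a \emph{head}, as a \emph{tail} or
as neither each bond between an odd and an even site of $I$. Choose the marking
probabilities so that the following ratios hold for each such pair of sites:
\begin{align*}
\mathbf P[\text{tail}]/\mathbf P[\text{no bond}]&=p(R')/2,\\
\mathbf P[\text{head}]/\mathbf P[\text{no bond}]&=p(\ell)/2 .
\end{align*}
Heads are used only for pairs within one cell. This is possible because $p$ is
decreasing.

A \emph{chain} is a sequence $v_1<\dots<v_k$ of unpinned odd sites in one cell
with the following properties. Consecutive sites are joined by bonds, $v_1$
carries exactly one head, $v_k$ carries at most one tail, and no other bond
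meets these sites. Distinct chains are disjoint.

Let $\cal B$ record the pinned set, the list of chains, and all the couplings
except the heads and tails of the chains. Heads and tails end on even sites, so
moving them does not affect which other sequences are chains. Given $\cal B$,
the chains are therefore independent. Each head ends at a uniform even site $i$
of its cell. A tail is present with probability
\begin{equation}
\pi=\frac{R'p(R')}{4+R'p(R')},
\end{equation}
and it ends at a uniform even site $j$ of $I$. The signs are uniform.

Now sum over the spins of the chains. A chain without a tail gives a constant.
A chain with a tail gives an \emph{effective bond}
$e^{\kappa J\sigma_i\sigma_j}$, with $J=\pm1$ uniform and
$\kappa=\atanh\theta^{k+1}$. Until the end of the Lemma below, configurations
are restricted to the remaining sites.

The number $n$ of chains in a cell has the same mean $\bar n$ in every cell.
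For two disjoint sequences, the probability that both are chains is the product
of the two probabilities times $\prod_{v,v'}(1-p_{vv'})^{-1}$. This factor is
at most $1+2e^{2zk}\sum_{v,v'}p_{vv'}$. Summing over pairs of sequences gives
$\Var n\le(1+2zke^{2zk})\bar n$. The mean number of effective bonds is
$\bar M=\pi\bar nR'/\ell$. Define
\begin{equation}
\Delta=\kappa+\Big(\frac{1+2zke^{2zk}}{\bar n}\Big)^{1/2}+\frac{R'\log R}{R\bar M\kappa^3}.
\end{equation}

\medskip\noindent{\bf Lemma.} {\it With a universal constant $C_1\ge1$,}
\begin{equation}
V(R)\le C_1\big[V(R')^{2/5}+\Delta^{1/2}\big].
\label{descent}
\end{equation}

To prove it we compare an integration by parts with a bound on the number of
directions that the spins can select. We take this idea from Ref.~\cite{FPR}.
The use of log-concavity of the disorder given the replicas follows
Ref.~\cite{Franz}. We may assume that $\kappa$ is small.

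Let $\sigma^1,\dots,\sigma^5$ be replicas of $\langle\cdot\rangle_\epsilon$,
and let $\sigma^0$ be an independent replica of $\langle\cdot\rangle_0$. Put
$s^l_{ij}=\sigma^l_i\sigma^l_j$. Let $Y$ be the matrix of the effective bonds,
so that $Y_{ij}$ is the sum of their signs from $i$ to $j$. For a matrix $v$
with entries bounded by a universal constant, put
\[
{\cal T}(v)=(\kappa\bar M)^{-1}\sum_{i,j}Y_{ij}v_{ij}.
\]

Given $\cal B$, the joint weight of $Y$ and $\sigma^1,\dots,\sigma^4$ is the
prior of $Y$ times four Boltzmann factors, divided by $ZZ_{\rm pin}^3$. Here
$Z$ and $Z_{\rm pin}$ are the free and the pinned partition functions.
Switching on one effective bond multiplies this ratio by
\[
1+\kappa J\Big(\sum_{l=1}^4s^l_{ij}-\langle s_{ij}\rangle_0-3\langle s_{ij}\rangle_\epsilon\Big)+O(\kappa^2).
\]
The laws of the six replicas with and without that bond differ by a factor
$1+O(\kappa)$. Sum over the chains and replace $n/\bar n$ by $1$. For $v$
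depending on ${\cal B},\sigma^1,\dots,\sigma^4$ we obtain
\begin{equation}
\E{\cal T}(v)=\E\avg_{ij}v_{ij}\Big(\sum_{l=1}^4s^l_{ij}-s^0_{ij}-3s^5_{ij}\Big)+O(\Delta),
\label{ibp}
\end{equation}
where the average is over the even sites of $I$.

Next condition on ${\cal X}=({\cal B},\sigma^1,\sigma^2)$. The law of $Y$ is
its prior times a weight
\[
\Psi(Y)\propto\frac{\exp[\kappa\,Y\cdot(s^1+s^2)]}{Z(Y)Z_{\rm pin}(Y)},
\]
which is log-concave in the real matrix $Y$. Fix $v$ and let
$\Psi_v=e^{\kappa^2Y\cdot v}\Psi$. Its derivatives of order $j\le4$ are
$O(\kappa^j\Psi_v)$.

Replace the contribution of one chain to $Y$ by a centered Gaussian matrix with
the same covariance, whose total variance is $\pi$. Expand to fourth order,
using Taylor's formula for the bond and the heat equation for the Gaussian. The
second-order terms agree, so the prior mean of $\Psi_v$ changes by a factor
$1+O(\pi\kappa^4)$. Replacing all the chains costs $e^{O(M\kappa^4)}$, where
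$M$ is $\pi$ times their number. The same holds for $v=0$.

Consider the Gaussian prior weighted by $\Psi$ and by any linear tilt. The
Brascamp--Lieb inequality \cite{BL} bounds the variance of $Y\cdot v$ by its
prior variance, which is $O(M)$. Hence there is a linear functional
$L_{\cal X}$ with
\begin{equation}
\log\E\big[e^{\pm\kappa^2(Y\cdot v-L_{\cal X}(v))}\,\big|\,{\cal X}\big]\le CM\kappa^4 .
\label{subg}
\end{equation}

We now choose $v$. Write $(x\cdot y)_a$ for the mean of $x_iy_i$ over the even
sites of $a$, and set
\[
d=\sigma^1-\sigma^2,\qquad e_a=\big(d\cdot(\sigma^3-\sigma^4)\big)_a .
\]
Take $v_{ij}=e_ae_bd_id_j$ for $i\in a$, $j\in b$. Given $\cal X$, this matrix
has at most $(R+1)^{R'/R}$ possible values. By (\ref{subg}) and Jensen's
inequality, the expected maximum of $|Y\cdot v-L_{\cal X}(v)|$ over these
values is $O(\kappa\bar M\Delta)$.

The same bound holds with $L_{\cal X}(v)$ replaced by
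$\E[Y|{\cal X}]\cdot v$, at the cost of a factor two. Writing
$\bar v=\E[v|{\cal X}]$, we get $\E{\cal T}(v-\bar v)=O(\Delta)$.

Insert $v-\bar v$ in (\ref{ibp}). The terms $l=1,2$ vanish, because $s^1$ and
$s^2$ are determined by $\cal X$. With
$X^l_{ab}=(d\cdot\sigma^l)_a(d\cdot\sigma^l)_b$ and
$\bar e_{ab}=\E[e_ae_b|{\cal X}]$, what remains is
\begin{equation}
\E\avg_{ab}(e_ae_b-\bar e_{ab})(X^3+X^4-X^0-3X^5)_{ab}=O(\Delta).
\label{key}
\end{equation}
In the next three estimates $\E$ includes the average over $a,b$. Put
$W=\E e_a^2e_b^2$. Since $\langle e_a^2\rangle_\epsilon$ is four times the mean
of $C_{ij}^2$ on the even sites of $a$, Jensen's inequality gives
$W\ge V(R)^2$.

First, let $S_l=\avg_ae_a(d\cdot\sigma^l)_a$. Then $S_3-S_4=\avg_ae_a^2$, and
so
\begin{equation}
\E e_ae_b(X^3+X^4)=\E(S_3^2+S_4^2)\ge W/2 .
\label{signal}
\end{equation}

Second, give the matrices on $a\times b$ the inner product normalized by the
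number of entries. Let $u$ be the matrix $(d_id_j)$ and let $C_{ab}$ be the
block of $C$, so that $\E|C_{ab}|^2=V_e(R')=:V'$. Fix the couplings and the
pins. Two independent copies of $u$ have inner product distributed as $e_ae_b$.
The second-moment operator of $u$ therefore has Hilbert--Schmidt norm
$\tau=\langle e_a^2e_b^2\rangle_\epsilon^{1/2}$, and $\E\tau^2=W$. For every
matrix $B$,
\begin{equation}
\langle(u\cdot B)^2\rangle_\epsilon\le\tau|B|^2 .
\label{tau}
\end{equation}
Averaging $e_ae_b$ over $\sigma^3,\sigma^4$ gives $U=2u\cdot C_{ab}$. For
$l\ne1,2$, $X^l$ is the inner product of $u$ with a unit matrix that is
conditionally independent of $u$. Thus, for $l=0,5$,
\begin{equation}
|\E e_ae_bX^l|=|\E UX^l|\le2\E\tau|C_{ab}|\le2(WV')^{1/2}.
\label{err1}
\end{equation}

Third, $\E\bar e_{ab}X^l=\E U\bar X^l$ with $\bar X^l=\E[X^l|{\cal X}]$. We
have $|\bar X^l|\le4$. By (\ref{tau}),
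$\E(\bar X^l)^2\le\E\tau\le W^{1/2}$ and
$\langle U^2\rangle_\epsilon\le4\tau|C_{ab}|^2$. Split according to whether
$\tau\le\tau_0=W^{1/4}$, and apply Cauchy--Schwarz to each part:
\begin{align}
|\E U\bar X^l|&\le2(\tau_0V')^{1/2}W^{1/4}+8(V'W/\tau_0)^{1/2}\nonumber\\
&=10\,V'^{1/2}W^{3/8}.
\label{err2}
\end{align}
Since $W\le256$, Eqs.~(\ref{key})--(\ref{err2}) give
$W\le C(V'^{1/2}W^{3/8}+\Delta)$. Hence $W\le C(V'^{4/5}+\Delta)$, which proves
the Lemma.

We now iterate (\ref{descent}) from large scales down. Each step loses a power
$5/2$, while the chains allow $R'$ to be almost $R^{1/(\rho-1)}$. This is the
origin of the condition $\rho<7/5$. Fix $A\in(5/2,3)$ such that
$\gamma=1-A(\rho_*-1)>0$. Until the end of the proof of Proposition 1,
constants may depend on $z,\beta,\rho_*,\eta$.

Let $R_0$ be the largest power of two not exceeding $D(e^{\eta/(\rho-1)}-1)$.
Then, for large $N$,
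\begin{gather}
R_0\ge\frac{\eta}{2\delta},\qquad\frac1{\rho-1}\le\frac{\log(2R_0+1)}{\eta},
\label{R0}\\
\sum_{|j|\le R_0}\mu_j\le2(\eta+\delta).
\label{short}
\end{gather}
In particular $R_0\ge\eta D$, and $R_0\to\infty$ as $\delta\to0$. Let $R_{j+1}$
be the largest power of two not exceeding $R_j^A$. Fix $A'\in(5/2,A)$. For
small $\delta$ we have $\log R_j\ge A'^j\log R_0$ and $R_1\ge D$.

Take $R=R_j$ and $R'=R_{j+1}$. Let $\ell$ be the largest power of two not
exceeding $\min(R,DR^\gamma)$. Then $\ell\ge R^\gamma/2$ and
$\eta/2\le\ell/D\le R^\gamma$, so (\ref{p}) gives
\[
\ell p(\ell)\ge c(\rho-1)R^{-\gamma/2},\qquad\pi\ge c(\rho-1)R^{\gamma-1}.
\]
Suppose $\ell\ge4k$. To bound $\bar n$, count only the chains that start in the
first half of the cell and whose steps are at most
$\max\{2,\min(D,\ell)/4k\}$. The sum of $p$ over the allowed lengths of one
step is at least $c(\rho-1)/k$. The head contributes $\ell p(\ell)/4$. The
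absence of other bonds and of pins costs at most a factor $2^{-k}e^{-2zk}$.
Therefore
\[
\bar n\ge\ell R^{-\gamma/2}\big[c(\rho-1)/k\big]^k .
\]
Together with (\ref{R0}) and $\kappa\ge\theta^{k+1}$, this yields
\begin{equation}
\Delta\le\kappa+R^{-\gamma/4}\exp\big[Ck\log(k\log R_0)\big].
\label{Delta}
\end{equation}

Set $w_0=\eta$ and $w_{j+1}=(w_j/2C_1)^{5/2}$, so that
$\log(1/w_j)\le C(5/2)^j$. At step $j$ choose $k=\lceil C_2(5/2)^j\rceil$, with
$C_2$ so large that $\kappa\le\frac12(w_j/2C_1)^2$. The exponent in
(\ref{Delta}) is at most $C(5/2)^j(j+1+\log\log R_0)$. As $R_0\to\infty$ this
is negligible against $A'^j\log R_0$, uniformly in $j$.

For small $\delta$ we thus have $\ell\ge4k$ and $\Delta\le(w_j/2C_1)^2$ at
every step. The Lemma gives
\begin{equation}
V(R_{j+1})\le w_{j+1}\ \Longrightarrow\ V(R_j)\le w_j
\label{step}
\end{equation}
whenever $R_{j+1}\le N/2$, uniformly in the pin density up to $1/2$.

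The induction is started by the pinning argument of Ref.~\cite{Montanari}.
Pinning a further site $j$ raises $\E m_0^2$ by
$\E C_{0j}^2/C_{jj}\ge\E C_{0j}^2$, so $d\,\E m_0^2/d\epsilon\ge\chi$. Some
density in $[\epsilon/2,\epsilon]$ therefore has $\chi\le2/\epsilon$. At this
density $V(R)\le2/(\epsilon R)$. Since $A'>5/2$, we have $V(R_j)\le w_j$ for
some large $j$ that does not depend on $N$. For $N\ge2R_j$, Eq.~(\ref{step})
gives $V(R_0)\le\eta$.

Apart from its value at the origin, $\mu$ is symmetric and decreasing. By
(\ref{short}), a shift by at most $R_0$ changes it by $O(\eta+\delta)$ in
$\ell^1$. The average of its translates over an arc of length $R_0$ has
seminorm at most $V(R_0)^{1/2}$. Hence $\|\mu\|\le\sqrt\eta+O(\eta+\delta)$,
and Proposition 1 is proved.

We turn to Proposition 2. Fix $z$ and $\beta$, and suppose that
$\delta,\epsilon,\|\mu\|$ and $\cal J$ all tend to zero along a sequence of
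models. We show that the replica symmetric cavity equations then hold, and that
they contradict an upper bound on the free energy. Call a site \emph{fresh} if
it is drawn from $\mu$ independently of everything else. Put $a_j=|m_j|$ and
$h_j=\atanh(\theta a_j)\le\beta$.

For any observable $|\varphi|\le1$, Cauchy--Schwarz gives
\[
\sum_j\mu_j|{\rm Cov}_\epsilon(\sigma_j,\varphi)|\le\Big(\sum_{i,j}\mu_i\mu_j|C_{ij}|\Big)^{1/2},
\]
and the right side has mean $o(1)$. So a fresh spin is asymptotically
independent of any fixed number of spins chosen before it, as in
Ref.~\cite{BCO}.

Up to $o(1)$ in total variation, the graph can be built as follows. Start with
site $0$ isolated. Join it, with random signs $J_s$, to a Poisson$(z)$ number
$t$ of fresh sites $j_1,\dots,j_t$. For fixed $t$, the law of each intermediate
graph is at most a constant times the physical law, up to the same $o(1)$. Our
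smallness assumptions therefore hold in these graphs too.

Adding a bond $(0,j)$ multiplies the probability of the pinned values by
\[
\frac{1+\theta J\langle\sigma_0\sigma_j\rangle_\epsilon}{1+\theta J\langle\sigma_0\sigma_j\rangle_0}.
\]
This ratio is bounded, and it tends to $1$ in probability because
${\cal J}\to0$. We may thus draw the pins before attaching site $0$, which is
itself unpinned with probability $1-o(1)$. The neighbors of $0$ are
asymptotically independent, and attaching $0$ changes the magnetizations of
further fresh sites by $o(1)$. For a fresh $j$ it follows that
\begin{equation}
(a_0,a_j)\simeq\Big(\Big|\tanh\sum_{s\le t}J_sh_{j_s}\Big|,\;a_j\Big).
\label{fix}
\end{equation}
Here $\simeq$ means that the means of continuous functions agree up to $o(1)$.
All the magnetizations on the right may be taken in the physical system. The
pair $(a_0,a_j)$ has a symmetric law.

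Moreover $\langle\sigma_0\sigma_j\rangle_0=m_0m_j+o(1)$ in probability. Adding
one bond shows that $\mathsf e=-2\E\langle{\cal H}\rangle_0/(zN)$ satisfies
\begin{equation}
\mathsf e=\E\frac{\theta+Ja_0a_j}{1+\theta Ja_0a_j}+o(1).
\label{en}
\end{equation}

Next we bound $F=N^{-1}\E\log Z$ by the interpolation of Ref.~\cite{FL}. Use
the profile $(a_j)$ of an independent copy of the system, and define
\[
f=\log\sum_{\sigma=\pm1}\prod_{s\le t}(1+\theta J_sa_{j_s}\sigma),\quad
b=\log(1+\theta Ja_0a_j).
\]
For $0<\zeta<1$ write $[f]_\zeta=\zeta^{-1}\log\E_Je^{\zeta f}$, where $\E_J$
averages over the signs only. We claim that
\begin{equation}
F\le\frac z2\log\cosh\beta+\E[f]_\zeta-\frac z2\E[b]_\zeta+o(1).
\label{FL}
\end{equation}

To see this, make the numbers of bonds Poisson and add the diagonal
$p(0)=2p(1)-p(2)$. Both changes cost $O(\delta)$. The function $p$ is now
convex and decreasing in the distance. It is a nonnegative combination of a
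constant and of triangular kernels, so $(p_{ij})$ is positive semidefinite.

Give an auxiliary index $\alpha$ Poisson--Dirichlet weights with parameter
$\zeta$. On ordered pairs place the factors
\[
1+\theta J\sigma_i\sigma_j,\quad1+\theta J\sigma_iy_j^\alpha,\quad1+\theta Jy_i^\alpha y_j^\alpha
\]
with Poisson intensities $\lambda p_{ij}/2$, $(1-\lambda)p_{ij}$ and
$\lambda p_{ij}/2$. Each occurrence of $y_j^\alpha$ is $a_j$ times a new random
sign, independent for different $\alpha$. The $\lambda$-derivative of the mean
logarithm of the partition function is
\[
-\sum_{n\ {\rm even}}\frac{\theta^n}{2n}\sum_{i,j}p_{ij}\,\E\langle\omega_i\omega_j\rangle\le0 .
\]
Here $\omega_i=\prod_{l\le n}\sigma_i^l-a_i^n\mathbf 1$, and $\mathbf 1$
indicates that each $\alpha$ occurs an even number of times among the $n$
replicas. Comparing $\lambda=1$ with $\lambda=0$ gives (\ref{FL}).

As functions of the signs, $f$ and $b$ oscillate by at most $\beta t$ and
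$2\beta$. Expanding (\ref{FL}) in $\zeta$ gives
\begin{gather}
F\le F_B-\tfrac12\zeta G+C(z)\zeta^2\beta^3+o(1),\label{exp}\\
F_B=\tfrac z2\log\cosh\beta+\E f-\tfrac z2\E b,\nonumber\\
G=\tfrac z2\E\Var_Jb-\E\Var_Jf .\nonumber
\end{gather}

We first compare $F_B$ with $F$. The quantities $f+t\log\cosh\beta$ and
$b+\log\cosh\beta$ are the logarithms of the partition functions of a star and
of a bond. Their outer spins have prior laws $\nu_j(\sigma)=(1+a_j\sigma)/2$.
Each logarithm equals an energy term, plus the means of the $\log\nu_j$, plus
an entropy.

The marginal of the star on one of its bonds is a bond measure. Its two input
magnetizations are $a_{j_s}$ and
$\tilde m_s=\tanh\sum_{s'\ne s}J_{s'}h_{j_{s'}}$. Let $L$ be the mean of
$\log\nu$ at one end of a bond. The Poisson property and (\ref{fix}) show that
the star contributes at most $z(\beta\mathsf e+L)+(1+z)\log2+o(1)$. The bond
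contributes at least $\beta\mathsf e+2L+o(1)$. Since
$F\ge z\beta\mathsf e/2$,
\begin{equation}
F_B\le F+(1+z)\log2+o(1).
\label{FB}
\end{equation}

We next show that $G$ is of order $\beta^2$. The parity argument below is a
discrete version of the one in Lemma 8 of Ref.~\cite{Franz}. Expand
$f=\sum_P\hat f_P\prod_{s\in P}J_s$. Up to a term that does not depend on the
signs, $f=\log\cosh\sum_sJ_sh_{j_s}$, so only even $|P|$ occur.

As a function of a single $J_s$, $f$ equals
$\log(1+\theta J_sa_{j_s}\tilde m_s)$ plus a constant. Sum the variances in the
single signs and use (\ref{fix}) again. This gives
$\E\sum_P|P|\hat f_P^2=z\E\Var_Jb+o(1)$, and hence
\begin{equation}
G\ge\E\sum_{|P|=4}\hat f_P^2-o(1).
\label{G}
\end{equation}

Since $z>2$, we can fix $\xi\in(0,1/2)$ with $\frac z2[1-H_2(\xi)]>1$, where
$H_2$ is the binary entropy in bits. A union bound over the $2^N$
configurations shows that, with probability tending to one, each of them
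violates at least a fraction $\xi$ of the bonds. Thus
$\mathsf e\le1-2\xi+o(1)$.

The ratio in (\ref{en}) has a nonnegative mean over $J$. For large $\beta$,
$h_0\le\beta/3$ implies $a_0\le\tanh(\beta/2)$, and the ratio is then at least
$\tanh(\beta/2)$. So, for large $\beta$ and far enough along the sequence,
$\mathbf P[h_0>\beta/3]\ge\xi$.

Divide $(\beta/3,\beta]$ into $100$ equal intervals. One of them, with left end
$h$, contains $h_0$ with probability at least $\xi/100$. By translation
invariance and Jensen's inequality, four fresh fields all lie in it with
probability at least $(\xi/100)^4$. Suppose this happens and $t=4$. We have
\[
\E_JJ_1J_2J_3J_4|J_1+J_2+J_3+J_4|=-\tfrac12
\]
and $0\le|x|-\log\cosh x\le\log2$. Therefore, for $\beta\ge18$,
\[
|\hat f_{\{1,2,3,4\}}|\ge\frac h2-\frac{4\beta}{150}-\log2\ge\frac\beta{10}.
\]
Thus $G\ge c_1(z)\beta^2-o(1)$ with $c_1(z)>0$.

With $\zeta=y/\beta$, Eqs.~(\ref{exp}) and (\ref{FB}) imply
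\[
\beta\big[\tfrac12c_1(z)y-C(z)y^2\big]\le(1+z)\log2 .
\]
Fix a small $y=y(z)$. The inequality fails for $\beta\ge\beta_0(z)$, which
proves Proposition 2.

The Theorem now follows. By monotonicity it suffices to treat small $\epsilon$.
Choose $\eta$ and then $\delta_0$ small, and work at the density given by
Proposition 1. There ${\cal J}\ge c_0$, while $\|\mu\|$ and $\delta$ are as
small as we wish compared with $c_0$.

The difference in (\ref{link}) equals $\cal J$ with the $j$-th term conditioned
on the presence of the bond $(0,j)$. Inserting this bond maps both correlations
by $x\mapsto(x+\theta J)/(1+\theta Jx)$, whose slope is at least $e^{-2\beta}$.
It also multiplies the probability of the pinned values by at least
$e^{-2\beta}$. The difference is therefore at least
$e^{-6\beta}({\cal J}-4z\delta)$, which proves (\ref{link}).

For (\ref{site}), pin the same set of sites according to two independent
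equilibrium configurations $\sigma,\sigma'$. Let $m,m'$ be the resulting
magnetizations. The two values of $\langle\sigma_0\sigma_j\rangle_\epsilon$
differ by $2\cal J$ in mean square. Since $\sum_j\mu_j\E C_{0j}^2\le\|\mu\|$ is
small,
\[
{\cal J}\le\sum_j\mu_j\E(m_0m_j-m_0'm_j')^2\le\frac4N\E\min_\pm|m\pm m'|^2 .
\]
The right side equals $8(\E\langle q\rangle_\epsilon-\E|m\cdot m'|/N)$. Finally,
\[
\E|\sigma\cdot\sigma'-m\cdot m'|/N\le2(\chi/N)^{1/4}\to0,
\]
so $\E|m\cdot m'|/N=\E\langle|q|\rangle_0+o(1)$. This completes the proof.

For comparison, the link overlap of the fully connected Gaussian chain can be
controlled for all $1<\rho<2$ from two known estimates. Theorem 1 of
Ref.~\cite{FPR} gives $aT\le\Var(q^2)\le\E(1-q^2)\le CT$ for small $T$ and
large $N$. Eq.~(14) of Ref.~\cite{Franz} gives
$\E(Q_j-q^2)\le CTj^{\rho/2-1}$. Here $Q_j\ge q^2$ is the spatial mean of the
squared overlap on arcs of length $j$.

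Define $q_l$ with normalized weights $\mu_r\propto|r|^{-\rho}$. Then
$j\mu_j(1-Q_j)\le1-q_l\le2(1-q^2)$, where the second inequality follows from
the positive semidefiniteness used above. Also
$(1-Q_j)^2\ge(1-q^2)^2-2(Q_j-q^2)$. For a large fixed $j$ this gives
$\E(1-q_l)^2\ge cT$, while $\E(1-q_l)\le2CT$. Hence $\Var(q_l)\ge cT/2$ at low
temperature, uniformly in $N$.

In conclusion, the diluted $\pm1$ chain has a spin-glass phase at finite
coordination number, and in that phase the states differ on a finite fraction
of the bonds. In the regimes of Tab.~\ref{tab} this proves the conclusion drawn
from simulations in Ref.~\cite{LPRR}, that neither the droplet nor the TNT
picture applies.

Several points remain open. Our constant $\delta_0$ is not explicit, so we do
not cover the exponents simulated in Ref.~\cite{LPRR} at $K=0$. The bound $7/5$
comes from the exponent in (\ref{descent}), and we do not expect it to be
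sharp. For the diluted chain we prove a jump of the overlaps and a cusp of the
coupled free energy, but not a lower bound on the variances of the unperturbed
overlaps. We have not addressed the dynamics.

\begin{thebibliography}{99}
\bibitem{Parisi} G. Parisi, J. Phys. A {\bf 13}, 1101 (1980).
\bibitem{FH} D. S. Fisher and D. A. Huse, Phys. Rev. Lett. {\bf 56}, 1601 (1986).
\bibitem{TNT} F. Krzakala and O. C. Martin, Phys. Rev. Lett. {\bf 85}, 3013 (2000);
M. Palassini and A. P. Young, {\it ibid.} {\bf 85}, 3017 (2000).
\bibitem{KAS} G. Kotliar, P. W. Anderson and D. L. Stein, Phys. Rev. B {\bf 27}, 602 (1983).
\bibitem{LPRR} L. Leuzzi, G. Parisi, F. Ricci-Tersenghi and J. J. Ruiz-Lorenzo,
arXiv:0801.4855.
\bibitem{Franz} S. Franz, arXiv:2612.43423.
\bibitem{OO} M. Okuyama and M. Ohzeki, preprint (December 2026), as reported in
Refs.~\cite{Franz,FPR}.
\bibitem{FPR} S. Franz, G. Parisi and F. Ricci-Tersenghi, arXiv:2612.47081.
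\bibitem{CPPS} S. Caracciolo, G. Parisi, S. Patarnello and N. Sourlas,
Europhys. Lett. {\bf 11}, 783 (1990).
\bibitem{BL} H. J. Brascamp and E. H. Lieb, J. Funct. Anal. {\bf 22}, 366 (1976).
\bibitem{Montanari} A. Montanari, Eur. Trans. Telecomm. {\bf 19}, 385 (2008).
\bibitem{BCO} V. Bapst and A. Coja-Oghlan, Random Struct. Alg. {\bf 49}, 694 (2016).
\bibitem{FL} S. Franz and M. Leone, J. Stat. Phys. {\bf 111}, 535 (2003);
D. Panchenko and M. Talagrand, Probab. Theory Relat. Fields {\bf 130}, 319 (2004).
\end{thebibliography}

\end{document}
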